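\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\reals}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\osc}{osc}

\title{Exponential mixing for the one-dimensional compressible\\
Navier--Stokes equations with random forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a viscous gas in a bounded interval, with pressure $A\rho^\gamma$,
$\gamma\geq1$, driven by a force which is white in time. We prove that an
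invariant measure exists. If a sufficiently large finite number of Fourier modes
is forced, this measure is unique and attracts every solution at an exponential
rate. No smallness is required of the data or of the noise. The proof treats the
density through a Langevin equation with state-dependent, degenerate friction,
whose stochastic convolution is estimated path by path.

Some consequences for the stationary density and for time averages are given,
and convergence in total variation is shown to fail.
\end{abstract}

\section{Introduction}

Consider a viscous barotropic gas of total mass one, which fills the interval
$(0,1)$ and is stirred by a random force. Its density $\rho$ and velocity $U$
solve
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\rho_t+(\rho U)_x=0,\\[4pt]
d(\rho U)+(\rho U^2+A\rho^\gamma)_x\,dt=\nu\,U_{xx}\,dt+\rho\,dW,\\[4pt]
U(t,0)=U(t,1)=0.
\end{array}\right.
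\end{equation}
Here $\nu,A>0$, $\gamma\geq1$, and
\[
W(t,x)=\sum_{k\geq1}b_k\,e_k(x)\,\beta_k(t),\qquad e_k(x)=\sqrt2\,\sin(k\pi x),
\]
where the $\beta_k$ are independent Brownian motions. A change of time replaces
$(\nu,A,b_k)$ by $(1,A\nu^{-2},b_k\nu^{-3/2})$, so we take $\nu=1$.

Label each particle by the mass $y\in[0,1]$ lying on its left, and let $q(t,y)$
be its position. The specific volume $v=q_y$ and the velocity $u=q_t$ satisfy
\begin{equation}\label{lagr}
v_t=u_y,\qquad
du=\Big(\frac{u_y}{v}-p\Big)_y dt+\sum_k b_k\,e_k(q)\,d\beta_k,\qquad
p=Av^{-\gamma},
\end{equation}
with $u=0$ at $y=0,1$. We work throughout with this form of the system.

\medskip

Our aim is to decide whether the gas has a single statistical equilibrium. We
prove that it does, for every $\gamma\geq1$, as soon as $b_1,\dots,b_N$ are
nonzero, where $N$ depends only on $A$, $\gamma$ and an upper bound for the size
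of the noise. The law of every solution converges to this equilibrium
exponentially fast.

\medskip

For incompressible flows in the plane, results of this kind are due to E,
Mattingly and Sinai \cite{ems}, Bricmont, Kupiainen and Lefevere \cite{bkl},
and Kuksin and Shirikyan (see \cite{ks}). Hairer and Mattingly \cite{hm} treated
highly degenerate noise. For damped wave equations, see \cite{mar}.

Much less is available for compressible flows. The one-dimensional stochastic
Cauchy problem was studied by Tornatore and Fujita Yashima \cite{tf}. In
\cite{bfhm}, stationary weak solutions were constructed in three dimensions. The
work closest to ours is that of Coti Zelati, Glatt-Holtz and Trivisa \cite{cgt},
who proved that \eqref{euler} has an invariant measure when $\gamma=1$. Their
result leaves open the existence for $\gamma>1$, and the uniqueness for every
$\gamma$. We know of no earlier uniqueness or mixing theorem for \eqref{euler}
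with noise of arbitrary size.

\medskip

The difficulty is best seen through the effective velocity $w=u-(\log v)_y$ of
Kanel' \cite{kanel} and Bresch and Desjardins \cite{bd}. For each particle it
solves the Langevin equation
\begin{equation}\label{langevin}
dw=-a\,(w-u)\,dt+\sum_k b_k\,e_k(q)\,d\beta_k,\qquad a:=\gamma p.
\end{equation}
The density is not smoothed by the dynamics. Its small scales are damped only by
the friction $a$, which depends on the state and vanishes in the vacuum limit.
In comparing two solutions one therefore meets integrals of the form
\begin{equation}\label{conv}
\int_0^t\exp\Big(-\int_s^t a(s',y)\,ds'\Big)\,dM(s,y),
\end{equation}
where $M$ is a martingale, and they have to be bounded uniformly in $y$. Their
integrand is not adapted.

Cerrai and Freidlin \cite{cf} faced the same obstruction in their study of large
deviations for the Langevin equation with state-dependent damping. They observed
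that, the position being differentiable in time, such integrals make sense path
by path, and that an integration by parts turns them into averages of increments
of the noise. We use their idea twice. It removes the stochastic integral from
\eqref{lagr}. More importantly, it gives a bound on \eqref{conv} which needs only
$a\geq0$, and this bound is what makes our coupling contract.

Two further ingredients are needed. One is an entropy evaluated on an auxiliary
density, which dominates the true one and has nondegenerate friction (Lemma
\ref{entropy}). The other is a finite-dimensional feedback which reduces the
difference of two solutions to an integral like \eqref{conv} (Lemma
\ref{contraction}).

\section{The setting and the method}

We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and scalar
product of $L^2(0,1)$, by $\|\cdot\|_\infty$ the supremum norm, and we write
$\osc f=\max f-\min f$. Integrals without limits are over $y\in(0,1)$.

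\begin{Hypothesis}\label{H1}
We have $A>0$, $\gamma\geq1$, and $\sum_k k^4b_k^2\leq B$ for some
$B\in(0,\infty)$.
\end{Hypothesis}

Unless otherwise stated, $C$ and $c$ are positive constants depending only on
$A,\gamma,B$.

The state of the system is $z=(\ell,u)$, where $\ell=\log v$. We set
\[
\X_0=\Big\{(\ell,u)\in C[0,1]\times L^2:\ \int e^\ell=1\Big\},\qquad
\X=\X_0\cap(H^1\times L^2),
\]
with the topologies of $C[0,1]\times L^2$ and $H^1\times L^2$, respectively.
Thus $\X$ corresponds to all positive densities in $H^1$ of mass one and all
velocities in $L^2$. We shall use the distances
\[
\Delta(z,z')=\|\ell-\ell'\|_\infty+\|u-u'\|,\qquad \mathsf d=\min\{\Delta,1\}.
\]

Under Hypothesis \ref{H1}, $W$ is continuous with values in $H^2\cap H^1_0$. The
position $q(t,y)=\int_0^yv(t)$ has time derivative $u$. Hence, as in \cite{cf},
the stochastic integral $n(t)=\sum_kb_k\int_0^te_k(q)\,d\beta_k$ can be
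integrated by parts:
\begin{equation}\label{n}
n(t)=W(t,q(t))-\int_0^tW_x(s,q(s))\,u(s)\,ds.
\end{equation}
For any continuous path $W$ in $H^2\cap H^1_0$ starting at $0$, a
\emph{solution} is a continuous path $z(t)$ in $\X_0$ such that
$u\in L^2_{\rm loc}([0,\infty);H^1_0)$ and
\begin{equation}\label{weak}
\ell_t=\frac{u_y}v,\qquad
u(t)=u(0)+\partial_y\int_0^t\Big(\frac{u_y}v-p\Big)ds+n(t),
\end{equation}
with $n$ given by \eqref{n}.

\begin{Proposition}\label{wp}
For every $z\in\X_0$ and every such path $W$ there is a unique global solution
starting at $z$. For each $T$, the map $(z,W)\mapsto z(\cdot)$ is Lipschitz on
bounded sets, from $\X_0\times C([0,T];H^2)$ to $C([0,T];\X_0)$. The same holds
with $\X$ in place of $\X_0$.
\end{Proposition}

The proof is given in Section \ref{proofs}. By uniqueness, the solution is
adapted, and after any time it depends only on the present state and on the
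later increments of $W$. It is therefore a strong Markov process, which solves
\eqref{lagr} in the It\^o sense. Its transition semigroup $P_t$ is Feller on
$\X_0$ and on $\X$. Our main result is the following.

\begin{Theorem}\label{main}
Assume Hypothesis \ref{H1}.
\begin{enumerate}
\item The semigroup $P_t$ has an invariant probability measure $\mu$ on $\X$,
concentrated on $H^1\times H^1_0$.
\item There exists $N=N(A,\gamma,B)$ such that, if $b_1,\dots,b_N$ are nonzero,
then $\mu$ is the only invariant probability measure on $\X$. Moreover, there is
$\kappa>0$ such that
\begin{equation}\label{mixing}
\Big|P_t\varphi(z)-\int_\X\varphi\,d\mu\Big|\leq C(z)\,e^{-\kappa t},
\qquad t\geq0,\quad z\in\X,
\end{equation}
whenever $|\varphi(z)-\varphi(z')|\leq\mathsf d(z,z')$ for all $z,z'$. The
constant $C(z)$ is bounded on bounded subsets of $\X$.
\end{enumerate}
\end{Theorem}

The constants $\kappa$ and $C(z)$ may depend on the whole sequence $(b_k)$. We
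deduce \eqref{mixing} from a variant of the weak Harris theorem of Hairer,
Mattingly and Scheutzow \cite{hms}. In this variant the time step depends on the
state, because a region of very low density takes a long time to fill. A
\emph{coupling at time $t$} of $z,z'$ is a pair of random variables with laws
$P_t(z,\cdot)$ and $P_t(z',\cdot)$. We write $\mathsf d_t$ for their distance.

\begin{Theorem}\label{harris}
Let $V:\X\to[1,\infty)$ be measurable, let $\e,\alpha_0\in(0,1)$ and $K\geq1$,
and set
\[
\alpha=\min\Big\{\alpha_0,\frac{\e}{2K(1+K^2)}\Big\},\qquad
R=\frac4\e\log(8K),\qquad \vartheta=\frac{e^{-KR}}{8K}.
\]
Assume the following.
\begin{enumerate}
\item[{\rm(C1)}] $P_te^{2\e V}(z)\leq K+Ke^{KV(z)-t/K}$ for all $t,z$.
\item[{\rm(C2)}] For all $t,z,z'$ there is a coupling with
$\E\,\mathsf d_t^\alpha\leq e^{K\alpha(V(z)+t)}\,\mathsf d(z,z')^\alpha$.
\item[{\rm(C3)}] There are $T\geq1$ and $\delta>0$ such that, if $V(z)\leq R$
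and $\mathsf d(z,z')\leq\delta$, there is a coupling with
$\E\,\mathsf d_T^\alpha\leq\vartheta\,\mathsf d(z,z')^\alpha$.
\item[{\rm(C4)}] There are $z_*$ and $R_*$ such that, for every $\delta'>0$ and
some $T'=T'(\delta')\geq1$,
\[
\inf_{V(z)\leq R}
P_{T'}\big(z,\{\mathsf d(\cdot,z_*)\leq\delta',\ V\leq R_*\}\big)>0.
\]
\end{enumerate}
Then every invariant probability measure $\mu$ on $\X$ satisfies
\eqref{mixing}, with $C(z)$ a multiple of $e^{\e V(z)}$. In particular there is
at most one.
\end{Theorem}

\begin{proof}
For a pair $(z,z')$ put $\bar V=V(z)+V(z')$ and
$\Xi=e^{\e V(z)}+e^{\e V(z')}\geq2e^{\e\bar V/2}$. A subscript $t$ denotes
evaluation on a coupling at time $t$. By (C1), for every coupling,
\begin{equation}\label{Xi}
\E\,\Xi_t^2\leq8K=e^{\e R/4}\ \text{ if }t\geq K^2\bar V,\qquad
\E\,\Xi_t^2\leq\vartheta^{-1}\ \text{ if }\bar V\leq R.
\end{equation}
Define
\[
\Psi^1=(\mathsf d/\delta)^{\alpha/2}\,\Xi,\qquad \Psi^2=1+\varsigma\,\Xi,\qquad
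\Psi=\min\{\Psi^1,\Psi^2\},
\]
with $\varsigma>0$ so small that $\Psi^2\leq2$ when $\bar V\leq R$. We claim
that, for $\varsigma$ and $\kappa$ small enough, every pair has a time
$\tau=\tau(z,z')\geq1$ and a coupling such that
\begin{equation}\label{step}
\E\,\Psi_\tau\leq e^{-\kappa\tau}\,\Psi.
\end{equation}

If $\bar V\leq R$ and $\Psi=\Psi^1$, then $\mathsf d\leq\delta$. By (C3),
\eqref{Xi} and the Cauchy--Schwarz inequality,
$\E\Psi^1_T\leq(\mathsf d/\delta)^{\alpha/2}\leq\Psi/2$. We take $\tau=T$.

If $\bar V\leq R$ and $\Psi=\Psi^2$, we use the independent coupling. By (C4)
there are $T'$ and $p_0>0$, independent of $\varsigma$, with
$\Pro(\Psi^1_{T'}\leq1/2)\geq p_0$. For small $\varsigma$ we get
\[
\E\Psi_{T'}\leq1-p_0/2+\varsigma\vartheta^{-1/2}\leq(1-p_0/4)\Psi .
\]
We take $\tau=T'$, and $\varsigma$ is now fixed.

If $\bar V>R$, we take $\tau=K^2\bar V$ and the coupling in (C2). The choice of
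$\alpha$ and \eqref{Xi} give
\[
\E\Psi^1_\tau\leq e^{\e\bar V/4}e^{\e R/8}(\mathsf d/\delta)^{\alpha/2}
\leq e^{-\e\bar V/8}\Psi^1,\qquad
\E\Psi^2_\tau\leq
\frac{1+\varsigma e^{\e R/8}}{1+\varsigma e^{\e\bar V/2}}\,\Psi^2 .
\]
For small $\kappa$, both factors are at most $e^{-\kappa K^2\bar V}$ on
$\{\bar V\geq R\}$. This proves \eqref{step}.

We may assume $\kappa K^2\leq\e/4$. If $t<\tau(z,z')$, then (C2) gives
\[
|P_t\varphi(z)-P_t\varphi(z')|\leq\min\{1,(\E\,\mathsf d_t^\alpha)^{1/2}\}
\leq\min\{1,C'e^{\e\bar V/4}\mathsf d^{\alpha/2}\},
\]
while $e^{\kappa t}\leq C'e^{\e\bar V/4}$, with $C'$ independent of $t,z,z'$.
For such $t$ we thus have
\begin{equation}\label{ind}
|P_t\varphi(z)-P_t\varphi(z')|\leq C''e^{-\kappa t}\,\Psi(z,z').
\end{equation}
If $t\geq\tau$, then \eqref{ind} at time $t-\tau\leq t-1$, together with
\eqref{step}, implies \eqref{ind} at time $t$ with the same constant. By
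induction on the integer part of $t$, \eqref{ind} holds for all $t$.

Finally, invariance and (C1) give, for every $L>0$,
\[
\int_\X\min\{e^{2\e V},L\}\,d\mu\leq\int_\X\min\{K+Ke^{KV-t/K},L\}\,d\mu .
\]
Letting $t\to\infty$ and then $L\to\infty$, we obtain
\begin{equation}\label{mumom}
\int_\X e^{2\e V}d\mu\leq K.
\end{equation}
It remains to use $\Psi\leq\Psi^2$ and integrate \eqref{ind} against $\mu(dz')$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

We have to construct $V$ and check (C1)--(C4). We begin with the integration by
parts of \cite{cf}, in the form in which we shall need it.

\begin{Lemma}\label{pathwise}
Let $a\geq0$, $M$ and $r$ be continuous real functions on $[s,t]$ with
$dr=-a\,r\,dt+dM$, and let $\Lambda(t,s)=\int_s^ta$. Then
\[
|r(t)|\leq e^{-\Lambda(t,s)}|r(s)|+\sup_{s'\in[s,t]}|M(t)-M(s')|.
\]
\end{Lemma}

\begin{proof}
Variation of constants and an integration by parts in the Stieltjes integral
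give
\[
r(t)=e^{-\Lambda(t,s)}\big(r(s)+M(t)-M(s)\big)
+\int_s^ta(s')e^{-\Lambda(t,s')}\big(M(t)-M(s')\big)\,ds'.
\]
The weights of the increments of $M$ are nonnegative and add up to one.
\end{proof}

Next we collect some identities. Let
\[
\Phi(v)=A\int_1^v(1-s^{-\gamma})\,ds\geq0,\qquad
\mathcal E=\frac12\|u\|^2+\int\Phi(v),\qquad
D=\int\frac{u_y^2}v=\int v\,\ell_t^2 .
\]
Since $\int v=1$, the function $\ell$ vanishes somewhere, and
\begin{equation}\label{elem}
\|u\|\leq\|u_y\|_{L^1}\leq D^{1/2},\qquad \int p\geq A,\qquad
\int\Phi(v)\leq\int p,\qquad \int pv=A+(\gamma-1)\int\Phi(v).
\end{equation}
The second relation is Jensen's inequality, and the third follows from
$\Phi(v)\leq(v-1)(A-p)$. For a solution, set
\[
F(t,s)=\ell(t)-\ell(s)-\int_s^tp\,ds'.
\]
By \eqref{weak},
\begin{equation}\label{Fy}
F_y(t,s)=u(t)-u(s)-n(t)+n(s).
\end{equation}
The derivative of $e^{\gamma F(t,s)}v(s)^\gamma$ with respect to $s$ is
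$\gamma Ae^{\gamma F(t,s)}$. This yields a representation of the type introduced
by Kazhikhov and Shelukhin \cite{kash}:
\begin{equation}\label{kazh}
v(t)^\gamma=e^{\gamma F(t,0)}v(0)^\gamma+\gamma A\int_0^te^{\gamma F(t,s)}\,ds .
\end{equation}

\begin{proof}[Proof of Proposition \ref{wp}]
In this proof, constants depend on bounds for the data and for $W$. Let
$T\leq1$, and let $\ell$ lie in the closed unit ball of $C([0,T]\times[0,1])$
centered at the initial value $\ell_0$. Put $v=e^\ell$ and
$q=\int_0^yv\big/\int v$. The second equation in \eqref{weak} is then a linear
uniformly parabolic Dirichlet problem for $\bar u=u-W(t,q)$:
\[
\bar u_t=\Big(\frac{u_y}v-p\Big)_y-W_x(t,q)\,u.
\]
As $q_y$ is bounded from below, we have
$\|W_x(t,q)-W_x(t,q')\|\leq C\|q-q'\|_\infty$. The standard energy estimate
therefore shows that $u$ is bounded in $C([0,T];L^2)\cap L^2(0,T;H^1_0)$, and is
Lipschitz in this norm with respect to $\ell$, $u(0)$ and $W$.

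Let $\hat F=\int_0^t(u_y/v-p)\,ds$. Then $\|\hat F\|\leq C\sqrt T$ and
$\|\hat F_y\|=\|u-u(0)-n\|\leq C$. By interpolation,
$\|\hat F\|_\infty\leq CT^{1/4}$. In the same way, the Lipschitz constant of
$\ell\mapsto\hat F$ is at most $CT^{1/4}$. Thus
$\ell\mapsto\ell_0+\hat F+\int_0^tp\,ds$ is a contraction of the ball for small
$T$. Its fixed point satisfies $v_t=u_y$, hence $\int v=1$. This gives local
existence, uniqueness and Lipschitz dependence in $\X_0$.

By \eqref{elem}, the quantity
$\bar{\mathcal E}=\frac12\|\bar u\|^2+\int\Phi(v)$ satisfies
\[
\frac{d\bar{\mathcal E}}{dt}=-D+\int W_x(t,q)\,(u_y-pv-u\bar u)
\leq C(1+\bar{\mathcal E}).
\]
So $\|u\|$, $\|n\|$ and $\|F_y\|$ are bounded on bounded time intervals. From
\eqref{kazh},
\[
\|\ell(t)\|_\infty\leq\osc\ell(t)\leq\osc\ell_0+\sup_{s\leq t}\|F_y(t,s)\|,
\]
and the local construction can be iterated up to any time. Finally, by
\eqref{Fy}, $F(t,s)$ is continuous in $(t,s)$ and locally Lipschitz in the data,
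with values in $H^1$. As $H^1$ is an algebra, the statement in $\X$ follows from
\eqref{kazh}.
\end{proof}

The entropy associated with \eqref{langevin} dissipates $\int a\,\ell_y^2$,
which gives little control where the density is small. We therefore replace
$\ell$ by a minorant $\zeta$, governed by a pressure law whose slope does not
vanish. For $s\in\reals$ let
\[
\psi(s)=A(e^{-\gamma s}-1)^+,\qquad g(s)=A+\psi(s)-\gamma A\,s^+,\qquad
\Theta(s)=e^{-s}\int_s^\infty e^{s'}\psi(s')\,ds'.
\]
Then $g(s)\leq Ae^{-\gamma s}$, with equality for $s\leq0$, and
$-g'(s)=\gamma A\max\{e^{-\gamma s},1\}$. The functions $\psi$ and $\Theta$ are
nonnegative, they vanish for $s\geq0$, and $\Theta'=-\Theta-\psi$.

For $z\in\X$ and $\zeta\in H^1$ with $\zeta\leq\ell$, define
\[
\HH(z,\zeta)=(1+\gamma A)\,\mathcal E+\frac12\|u-\zeta_y\|^2+\int v\,\Theta(\zeta).
\]
Given a solution in $\X$ and $\zeta_0\in H^1$ with $\zeta_0\leq\ell(0)$, let
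$\zeta$ solve
\[
\zeta(t)=\zeta_0+F(t,0)+\int_0^tg(\zeta(s))\,ds.
\]
Since $g$ is decreasing and $g'$ is locally Lipschitz, this equation has a
unique global solution, which is adapted and continuous in $H^1$.

\begin{Lemma}\label{entropy}
Under Hypothesis \ref{H1}, we have $\zeta(t)\leq\ell(t)$, and
$\HH(t)=\HH(z(t),\zeta(t))$ satisfies
\begin{equation}\label{dH}
d\HH\leq\big[C-c\,(\HH+D+\|p\|_\infty)\big]dt+dM,\qquad
d\langle M\rangle\leq C\,\HH\,dt,
\end{equation}
for a continuous local martingale $M$.
\end{Lemma}

\begin{proof}
We have $(\ell-\zeta)_t=p-g(\zeta)\geq g(\ell)-g(\zeta)$, so that
$\zeta\leq\ell$. Thus $\hat p:=Ae^{-\gamma\zeta}\geq p$. Set
\[
\hat D=\int|g'(\zeta)|\,\zeta_y^2\geq\gamma A\|\zeta_y\|^2,\qquad
G=\int v\,(\Theta+\psi)(\zeta)\,(\hat p-p)\geq0.
\]
By \eqref{Fy}, the function $\hat w=u-\zeta_y$ solves
$d\hat w=-g(\zeta)_y\,dt+dn$. Moreover,
\[
-\langle\hat w,g(\zeta)_y\rangle
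=-\hat D+\int\psi(\zeta)u_y+\gamma A\int u\,(\zeta^+)_y
\leq-\frac12\hat D+\int\psi(\zeta)u_y+\frac{\gamma A}2\|u\|^2 .
\]
We have $\zeta_t=\ell_t-p+g(\zeta)$, and $g(\zeta)=\hat p$ wherever
$(\Theta+\psi)(\zeta)\neq0$. Therefore
\[
\frac d{dt}\int v\,\Theta(\zeta)=-\int\psi(\zeta)u_y-G.
\]
It\^o's formula also gives $d\mathcal E\leq(B-D)\,dt+\langle u,dn\rangle$.
Adding up and using $\|u\|^2\leq D$, we get
\[
d\HH\leq\Big(C-D-\frac12\hat D-G\Big)dt+dM,\qquad
dM=\langle(1+\gamma A)u+\hat w,\,dn\rangle .
\]
The bound on $\langle M\rangle$ is immediate. It remains to show that
\begin{equation}\label{coerc}
\|\hat p\|_\infty+\HH\leq C(1+D+\hat D+G).
\end{equation}

On the set $\{v\geq1/2\}$ we have $p\leq2^\gamma A$, and the integral of $v$
over this set is at least $1/2$. Hence
$G\geq\frac12\big((\min\hat p-2^\gamma A)^+\big)^2$. Since also
$\|(\hat p^{1/2})_y\|^2\leq\gamma\hat D/4$, we obtain the bound on
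$\|\hat p\|_\infty$. By \eqref{elem}, $\mathcal E$ and $\|\hat w\|^2$ are then
bounded as required.

The integral of $v\Theta(\zeta)$ over $\{\hat p-p\geq A/2\}$ is at most $2G/A$.
At the remaining points where $\zeta<0$ we have $p\geq\hat p/2$, so that
$v\leq2e^\zeta$ and
\[
v\,\Theta(\zeta)\leq2\int_\zeta^0e^s\psi(s)\,ds\leq2\hat p .
\]
This proves \eqref{coerc}.
\end{proof}

We can now define
\[
V(z)=1+\inf\big\{\HH(z,\zeta):\ \zeta\in H^1,\ \zeta\leq\ell\big\}
+\log\big(1+\|v^\gamma\|_{H^1}\big).
\]
As $\Theta$ is nonincreasing, $\Theta(\max\zeta)\leq\HH$. Since
$\Theta(s)\geq c|s|-C$ for $s<0$ and $\|\zeta_y\|^2\leq C\HH$, it follows that
\begin{equation}\label{minl}
-\min\ell\leq-\min\zeta\leq C(1+\HH(z,\zeta)).
\end{equation}
Consequently
\begin{equation}\label{Vcontrols}
\|u\|^2+\|\ell\|_\infty\leq CV(z),\qquad
\|\ell\|_{H^1}+\|p\|_{H^1}\leq e^{CV(z)}.
\end{equation}
The choice $\zeta=\ell$ shows that $V$ is bounded on bounded subsets of $\X$. It
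is also continuous on $\X$. Indeed, almost minimizing $\zeta$ are locally
bounded in $H^1$, and $\zeta-\|\ell-\ell'\|_\infty$ is admissible for $z'$
whenever $\zeta$ is admissible for $z$.

We shall use the exponential inequality for a continuous Hilbert space valued
martingale $M$ starting at $0$ (see \cite{pin}): if its scalar quadratic
variation is at most $\sigma^2$, then
$\Pro(\sup\|M\|\geq x)\leq2e^{-x^2/2\sigma^2}$. In particular,
\begin{equation}\label{bern}
\Pro\Big(\sup_{s'\in[s,t]}\|n(s')-n(s)\|\geq x\Big)
\leq2\exp\Big(-\frac{x^2}{4B(t-s)}\Big).
\end{equation}

\begin{Lemma}\label{moments}
Let $I(t)=\int_0^te^{s-t}D(s)\,ds$. Under Hypothesis \ref{H1}, there exists
$\e=\e(A,\gamma,B)\in(0,1)$ such that, for every $z\in\X$ and $t\geq0$,
\begin{gather}
\E\exp\Big(\e\int_0^t(D+\|p\|_\infty)\,ds\Big)\leq e^{C(V(z)+t)},\label{expD}\\
\E\sup_{s\in[t,t+1]}e^{2\e(V(z(s))+I(s))}\leq C+Ce^{CV(z)-ct}.\label{expV}
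\end{gather}
Moreover, for $s\leq t$,
\begin{equation}\label{friction}
\min_y\int_s^tp(s',y)\,ds'\geq
A(t-s)-C\big(V(z(s))+V(z(t))\big)-\|n(t)-n(s)\|.
\end{equation}
\end{Lemma}

\begin{proof}
Choose $\zeta_0$ with $\HH(0)\leq V(z)$. By \eqref{dH}, for small $\e_1$,
\[
c\int_0^t(D+\|p\|_\infty)\,ds\leq V(z)+Ct+M(t)-\frac{\e_1}2\langle M\rangle(t).
\]
Multiplying by $\e_1$ and taking exponentials, we get \eqref{expD}.

Let $\KK=\HH+cI$, with $c\leq1$ as in \eqref{dH}. Since $I'=D-I$, we have
$d\KK\leq(C-c\KK)\,dt+dM$. If $\e_1$ is small, It\^o's formula shows that the
drift of $e^{2\e_1\KK}$ is at most $C-e^{2\e_1\KK}$, and that
$e^{2\e_1(\KK(t)-Ct)}$ is a supermartingale. Set $\KK_j=\sup_{[j,j+1]}\KK$.
Gronwall's lemma and the maximal inequality for supermartingales give
\begin{equation}\label{Kj}
\E\,e^{\e_1\KK_j}\leq C\big(1+e^{CV(z)-j}\big).
\end{equation}

By Jensen's inequality $\int\ell(t)\leq0$. Hence \eqref{elem} and \eqref{minl}
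yield $\int F(t,s)\leq C(1+\HH(s))-A(t-s)$. We also have
\[
\|e^{\gamma F}\|_{H^1}\leq\exp\Big(\gamma\int F+2\gamma\|F_y\|\Big).
\]
For integers $i\leq j$ put
$Z_{ij}=\KK_i+\KK_j+\sup_{s\in[i,j+1]}\|n(s)-n(i)\|$. From \eqref{Fy} and
\eqref{kazh},
\[
\sup_{[j,j+1]}\|v^\gamma\|_{H^1}\leq
C\|v(0)^\gamma\|_{H^1}e^{-\gamma Aj+CZ_{0j}}
+C\sum_{i=0}^je^{-\gamma A(j-i)+CZ_{ij}}.
\]
For small $\e_2$, H\"older's inequality, \eqref{bern} and \eqref{Kj} give
\[
\E\,e^{C\e_2Z_{ij}}\leq C\big(1+e^{CV(z)-i}\big)\,e^{C\e_2^2(j-i)}.
\]
Take $\e_2\leq1$ with $C\e_2\leq\gamma A/2$. By subadditivity of
$x\mapsto x^{\e_2}$ we can sum over $i$, and we obtain
\[
\E\sup_{[j,j+1]}\|v^\gamma\|_{H^1}^{\e_2}\leq C+Ce^{CV(z)-cj}.
\]
Together with \eqref{Kj} and the Cauchy--Schwarz inequality, this proves
\eqref{expV}.

Finally, the function $\int_s^tp\,ds'=\ell(t)-\ell(s)-F(t,s)$ has mean at least
$A(t-s)$, by \eqref{elem}. Bounding its oscillation by \eqref{Fy} and
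\eqref{Vcontrols}, we get \eqref{friction}.
\end{proof}

We now compare two solutions $z(t)$ and $\tilde z(t)$, starting at $z,z'\in\X$
and driven by the same noise. We allow an additional force $f$ in the equation
for $\tilde u$. Put
\[
\theta=\tilde\ell-\ell,\qquad\eta=\tilde u-u,\qquad\xi=\tilde q-q,\qquad
m(t)=\sum_kb_k\int_0^t\big(e_k(\tilde q)-e_k(q)\big)\,d\beta_k ,
\]
and write $\Delta_t$, $\mathsf d_t$ for the distances between $z(t)$ and
$\tilde z(t)$. Then
\begin{equation}\label{diff}
\xi_t=\eta,\qquad
\theta_t=\frac{\eta_y}{\tilde v}-\ell_t\,(1-e^{-\theta}),\qquad
d\eta=(\theta_t+p-\tilde p)_y\,dt+f\,dt+dm.
\end{equation}
The function $\xi$ vanishes at $y=0,1$, and $\xi_y=\tilde v-v=\bar v\theta$,
where $0<\bar v\leq(v+\tilde v)/2$. Therefore
\begin{equation}\label{basic}
\|\xi\|\leq\|\theta\|_\infty\leq\osc\theta,\qquad
d\langle m\rangle\leq C\|\xi\|^2dt.
\end{equation}

\begin{Lemma}\label{stability}
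Assume Hypothesis \ref{H1} and let $f=0$. There exists
$\alpha_1=\alpha_1(A,\gamma,B)\in(0,1)$ such that
\[
\E\,\mathsf d_t^\alpha\leq e^{C\alpha(V(z)+t)}\,\mathsf d_0^\alpha,
\qquad t\geq0,\quad0<\alpha\leq\alpha_1.
\]
\end{Lemma}

\begin{proof}
We may assume $0<\Delta_0<1$. Let $\sigma$ be the first time at which
$\|\theta\|_\infty=1$. Since $\mathsf d_t\leq\Delta_{t\wedge\sigma}$, we work on
$[0,\sigma]$. There $\tilde v\leq ev$ and
$|p-\tilde p|\leq C\|p\|_\infty|\theta|$.

Let $J(t)=\int_0^t\|p-\tilde p\|_\infty ds$. Let $\eta^1$ solve the Dirichlet
problem
\[
\eta^1_t=\Big(\frac{\eta^1_y}{\tilde v}+p-\tilde p\Big)_y,\qquad\eta^1(0)=0,
\]
and set $\omega^1=\int_0^t(\eta^1_y/\tilde v+p-\tilde p)\,ds$, so that
$\omega^1_y=\eta^1$. We claim that
\begin{equation}\label{eta1}
\|\eta^1(t)\|^2\leq\int_0^t\|p-\tilde p\|_\infty^2ds,\qquad
\|\omega^1(t)\|_\infty\leq J(t).
\end{equation}
The first bound is the energy estimate, in which we use $\int\tilde v=1$. The
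second is the maximum principle. Namely, $\phi=(\pm\omega^1-J)^+$ satisfies
\[
\frac12\frac d{dt}\int\tilde v\phi^2\leq-\int\tilde u\,\phi\,\phi_y-\|\phi_y\|^2
\leq\frac14\|\tilde u\|_\infty^2\|\phi\|^2,
\]
and so it vanishes, by Gronwall's lemma.

The remainder $\eta^2=\eta-\eta^1$ solves
$d\eta^2=\big(\eta^2_y/\tilde v-\ell_t(1-e^{-\theta})\big)_ydt+dm$. Hence
\[
d\|\eta^2\|^2\leq C(1+D)\|\theta\|_\infty^2dt+2\langle\eta^2,dm\rangle .
\]
On the other hand, integrating \eqref{diff} in time gives
\[
\Big(\theta(t)-\theta(0)+\int_0^t(p-\tilde p)\,ds-\omega^1(t)\Big)_y
=\eta^2(t)-\eta(0)-m(t).
\]
By \eqref{basic} and \eqref{eta1}, this implies
$\|\theta\|_\infty\leq2\Delta_0+4J+\|\eta^2\|+\|m\|$.

Thus $Y=\Delta_0^2+J^2+\|\eta^2\|^2+\|m\|^2$ satisfies
$\|\theta\|_\infty^2\leq CY$, and It\^o's formula yields
\[
d\log Y\leq C(1+D+\|p\|_\infty)\,dt+dM,\qquad d\langle M\rangle\leq C\,dt,
\qquad Y(0)\leq2\Delta_0^2.
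\]
Moreover, by \eqref{eta1},
\[
\Delta_{t\wedge\sigma}\leq C\Big(1+\sqrt t\,\sup_{[0,t]}\|p\|_\infty\Big)
\sup_{[0,t\wedge\sigma]}Y^{1/2}.
\]
We raise this to a small power $\alpha_1$ and apply H\"older's inequality. The
factors are controlled by \eqref{Vcontrols}, \eqref{expD}, \eqref{expV} and the
exponential inequality for $M$. This proves the assertion for
$\alpha=\alpha_1$, and Jensen's inequality gives it for smaller $\alpha$.
\end{proof}

The next lemma is the main step. Steering one solution toward another by a shift
of the noise is a standard device \cite{hairer,hms,bks}. What has to be found is
a shift in finitely many modes which also makes the densities converge. The
splitting of $\theta$ used below is related to Pego's change of variables in
viscoelasticity \cite{pego}.

\begin{Lemma}\label{contraction}
Under Hypothesis \ref{H1}, there exists
$\alpha_0=\alpha_0(A,\gamma,B)\in(0,\alpha_1/2]$ with the following property.
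For every $\alpha\in(0,\alpha_0]$ and $R,\vartheta>0$ there is $N$, depending
only on $\alpha,R,\vartheta,A,\gamma,B$, such that {\rm(C3)} holds whenever
$b_1,\dots,b_N$ are nonzero.
\end{Lemma}

\begin{proof}
Let $\la$ be a large integer, and set
\[
N=\la^{13},\qquad L=\frac3A\log\la,\qquad t_j=jL,\qquad T=t_{24}.
\]
Assume $V(z)\leq R$ and $\Delta_0\leq\la^{-10}$. The constants $C,c$ below do
not depend on $R$ or $\la$. The inequalities are valid for all $\la$ larger than
a number depending only on $R,A,\gamma,B$.

\smallskip
\emph{Step 1: the feedback.} Define
\[
\chi=\eta+\la\xi,\qquad\omega(t,y)=\theta(t,0)+\int_0^y\chi,\qquad
r=\theta-\omega,\qquad S=\|r\|_\infty+\|\chi\|+\|\xi\|.
\]
By \eqref{basic},
\begin{equation}\label{S}
\|\theta\|_\infty\leq2\|r\|_\infty+\|\chi\|,\qquad\|\omega\|_\infty\leq3S,\qquad
\Delta\leq3\la S,\qquad S\leq5\la\Delta.
\end{equation}
Let $\Pi$ be the orthogonal projection in $L^2(dy)$ onto the span of
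$e_1(\tilde q),\dots,e_N(\tilde q)$. With $a=\gamma p$, we take
\[
f=-\Pi f^*=:\sum_{k\leq N}f_k\,e_k(\tilde q),\qquad f^*=\la\eta+(a\omega)_y,
\]
up to a stopping time $\tau$, and $f=0$ afterwards. Thus $\tilde z$ is the
solution driven by the path $W+\sum_{k\leq N}e_k\int_0^\cdot f_k\,ds$. We set
$\tau=\tau_1\wedge\tau_2\wedge\tau_3$, where
\begin{align*}
\tau_1&=\inf\{t:\ C_*(V(z(t))+I(t))\geq\log\la\},\\
\tau_2&=\inf\{t_{j+1}:\ \|n(t_{j+1})-n(t_j)\|>\log\la\},\\
\tau_3&=\inf\{t:\ S(t)\geq\la^{-5}\}.
\end{align*}
Here $C_*=C_*(A,\gamma,B)$ is larger than the absolute constant $C_1\geq1$ of
Step 2. By \eqref{Vcontrols} and \eqref{friction}, it can be taken so large that
\begin{gather}
\|a\|_\infty+\|a_y\|+\|v\|_\infty+\|1/v\|_\infty\leq\la
\quad\text{on }[0,\tau],\label{before}\\
\min_y\int_{t_j}^{t_{j+1}}a(s,y)\,ds\geq\log\la
\quad\text{if }\tau>t_{j+1}.\label{damped}
\end{gather}
The Gram matrix of the $e_k(\tilde q)$ is bounded below by $\min(1/\tilde v)$,
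as one sees from the change of variable $x=\tilde q(y)$. Hence, before $\tau$,
\begin{equation}\label{fk}
\|f^*\|\leq C\la^2S,\qquad\sum_{k\leq N}f_k^2\leq C\la^5S^2\leq1.
\end{equation}

To see that the controlled solution exists, note that $(f_k)$ is a function of
$z(t)$ and $\tilde z(t)$, Lipschitz in $\tilde z(t)$ on bounded subsets of
$\X_0$. Compose it with the projection onto the unit ball of $\reals^N$. By
Proposition \ref{wp}, Picard iteration for $t\mapsto(f_k(t))$ converges for each
path $W$ and gives an adapted solution. By \eqref{fk}, the truncation is
inactive before $\tau$, and at time $\tau$ we switch the force off.

\smallskip
\emph{Step 2: the equations for $r$, $\xi$ and $\chi$ before $\tau$.}
We have $r_y=\theta_y-\eta-\la\xi$ and
$f+\la\eta=(1-\Pi)f^*-(a\omega)_y$. So \eqref{diff} gives
\[
dr_y=-\big[(p-\tilde p-a\omega)_y+(1-\Pi)f^*\big]dt-dm.
\]
Put $h_0=p-\tilde p-a\theta$. Since $r(t,0)=0$, integration in $y$ gives
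\begin{equation}\label{req}
dr=-(ar+h)\,dt-d\int_0^ym,\qquad
h=h_0-h_0(t,0)+\int_0^y(1-\Pi)f^* .
\end{equation}
Here $|h_0|\leq C\la\theta^2\leq C\la^{-4}S$. The $k$-th sine coefficient of the
indicator of an interval has modulus at most $1/k$. Composing the $N$-th partial
sum for $\mathbf 1_{[0,\tilde q(y)]}$ with $\tilde q$, we find
\[
\|(1-\Pi)\mathbf 1_{[0,y]}\|^2\leq\|1/\tilde v\|_\infty/N .
\]
As $\Pi$ is self-adjoint, \eqref{before}, \eqref{fk} and the choice of $N$ yield
\begin{equation}\label{h}
\|h\|_\infty\leq C\la^{-4}S\leq\la^{-3}S.
\end{equation}

Next, $\xi_t+\la\xi=(\theta-r)_y$, and therefore
\begin{equation}\label{xieq}
\frac d{dt}\|\xi\|^2+2\la\|\xi\|^2=2\int\bar v\,\theta\,(r-\theta)
\leq\frac12\int\bar v\,r^2\leq\frac12\|r\|_\infty^2 .
\end{equation}

Finally, $d\chi=(\theta_t+ar+h)_y\,dt+dm$. Since
$\xi_y/\tilde v=1-e^{-\theta}$, this reads
\[
d\chi=\Big(\frac{\chi_y}{\tilde v}-\la\omega-h_1\Big)_ydt+dm,\qquad
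h_1=\ell_t(1-e^{-\theta})+\la(1-e^{-\theta}-\theta)+(\la-a)r-h.
\]
The function $\chi$ vanishes at $y=0,1$, and $\omega_y=\chi$. By It\^o's
formula,
\[
d\|\chi\|^2\leq\Big(-2\la\|\chi\|^2+\frac12\int\tilde v\,h_1^2+C\|\xi\|^2\Big)dt
+2\langle\chi,dm\rangle .
\]
Up to an absolute constant, $\int\tilde v\,h_1^2$ is bounded by
$D\|\theta\|_\infty^2+\la^2\|r\|_\infty^2+\la^{-6}S^2$. With
$Y=\|r\|_\infty^2+\|\xi\|^2$, we get from \eqref{S}
\[
d\|\chi\|^2\leq(C_1D-\la)\|\chi\|^2dt+C(D+\la^2)Y\,dt+2\langle\chi,dm\rangle .
\]
Let $\Gamma=e^{-C_1I}\|\chi\|^2$. Since $I'=D-I$ and $C_1I\leq\log\la$, we
conclude that
\begin{equation}\label{Geq}
d\Gamma\leq-\frac\la2\,\Gamma\,dt+C(D+\la^2)Y\,dt+dM,\qquad
\Gamma\leq\|\chi\|^2\leq\la\Gamma,
\end{equation}
where $M$ is a martingale. The same two facts give
$C\int_0^{\tau\wedge T}(D+\la^2)\,dt\leq\la^3$.

\smallskip
\emph{Step 3: contraction on each interval $[t_j,t_{j+1}]$.} Let
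\[
Q=Y+\la^{-4}\Gamma,\qquad\text{so that}\qquad Q\leq S^2\leq3\la^5Q.
\]
Fix $j<24$ and work on $\{\tau>t_j\}$. Let $\E_j$ be the conditional expectation
at time $t_j$. Put $\tau'=\tau\wedge t_{j+1}$ and $Y^*=\sup_{[t_j,\tau']}Y$,
which is bounded. Integrating \eqref{Geq}, first as it stands and then with the
factor $e^{\la t/2}$, we obtain
\begin{gather}
\E_j\Gamma(\tau')+\frac\la2\,\E_j\int_{t_j}^{\tau'}\Gamma\,dt
\leq\Gamma(t_j)+\la^3\,\E_jY^*,\label{G1}\\
\E_j\big[\Gamma(t_{j+1});\tau>t_{j+1}\big]
\leq e^{-\la L/2}\Gamma(t_j)+\la^3\,\E_jY^*.\label{G2}
\end{gather}
In particular,
\begin{equation}\label{intS}
\E_j\int_{t_j}^{\tau'}S^2dt\leq C\la^4\big(Q(t_j)+\E_jY^*\big).
\end{equation}

We now apply Lemma \ref{pathwise} to \eqref{req}, for every $y$ and every path.
Since $|\int_0^ym|\leq\|m\|$, we get for $t\in[t_j,\tau']$
\begin{equation}\label{rbound}
\|r(t)\|_\infty\leq
\exp\Big(-\min_y\int_{t_j}^ta\,ds\Big)\|r(t_j)\|_\infty+\varrho,
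\end{equation}
where
\[
\varrho=\int_{t_j}^{\tau'}\|h\|_\infty dt+2\sup_{[t_j,\tau']}\|m-m(t_j)\|.
\]
Also, by \eqref{xieq},
\begin{equation}\label{xibound}
\|\xi(t)\|^2\leq e^{-2\la(t-t_j)}\|\xi(t_j)\|^2
+\frac1{4\la}\sup_{[t_j,t]}\|r\|_\infty^2 .
\end{equation}
These two bounds give $Y^*\leq C(Y(t_j)+\varrho^2)$ and
$\int_{t_j}^{\tau'}\|\xi\|^2dt\leq CL\la^{-1}Y^*$. Using \eqref{h} and
\eqref{intS} for the first term of $\varrho$, and Doob's inequality and
\eqref{basic} for the second, we find
\[
\E_j\varrho^2\leq CL\la^{-1}\big(Q(t_j)+\E_jY^*\big).
\]
As $L/\la$ is small, it follows that
\begin{equation}\label{Ystar}
\E_jY^*\leq CQ(t_j),\qquad\E_j\varrho^2\leq CL\la^{-1}Q(t_j).
\end{equation}

On $\{\tau>t_{j+1}\}$, the exponential in \eqref{rbound} at $t=t_{j+1}$ is at
most $1/\la$, by \eqref{damped}. Combining \eqref{G1}, \eqref{G2} and
\eqref{rbound}--\eqref{Ystar}, we get
\[
\E_j\big[Q(t_{j+1});\tau>t_{j+1}\big]\leq CL\la^{-1}Q(t_j)\leq\la^{-1/2}Q(t_j),
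\qquad\E_jQ(\tau')\leq CQ(t_j).
\]
We iterate over the $24$ intervals and use \eqref{S} and \eqref{intS}. Since
$Q(0)\leq25\la^2\Delta_0^2$, the result is
\begin{equation}\label{total}
\E\big[\Delta_T^2;\tau>T\big]\leq C\la^{-3}\Delta_0^2,\qquad
\E\,S(\tau\wedge T)^2+\E\int_0^{\tau\wedge T}S^2dt\leq C\la^7\Delta_0^2 .
\end{equation}

\smallskip
\emph{Step 4: the event $\{\tau\leq T\}$.} By \eqref{expV}, \eqref{bern} and
\eqref{total}, respectively,
\begin{gather*}
\Pro(\tau_1\leq T)\leq C_R(T+1)\la^{-2\e/C_*},\qquad
\Pro(\tau_2\leq T)\leq48\,\la^{-A/(12B)},\\
\Pro(\tau=\tau_3\leq T)\leq C\la^{17}\Delta_0^2\leq C\la^{-3}.
\end{gather*}
Thus $\Pro(\tau\leq T)\leq C_R\la^{-c}$, with $c$ independent of $R$.

After $\tau$ there is no control. On $\{\tau\leq T\}$ we have
$V(z(\tau))+T\leq C\log\la$. Hence the strong Markov property, Lemma
\ref{stability}, \eqref{S} and \eqref{total} give
\[
\E\big[\mathsf d_T^{2\alpha};\tau\leq T\big]
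\leq\la^{C\alpha}\,\E\,\Delta_{\tau\wedge T}^{2\alpha}
\leq\la^{C\alpha}\Delta_0^{2\alpha},\qquad2\alpha\leq\alpha_1 .
\]
By the Cauchy--Schwarz inequality and \eqref{total},
\[
\E\,\mathsf d_T^\alpha\leq
\big(\la^{-\alpha}+C_R\,\la^{C\alpha-c/2}\big)\Delta_0^\alpha .
\]
We fix $\alpha_0\leq\alpha_1/2$ with $C\alpha_0\leq c/4$. Given
$\alpha\leq\alpha_0$, $R$ and $\vartheta$, we then fix $\la$ so large that
$\E\,\mathsf d_T^\alpha\leq\frac12\vartheta\Delta_0^\alpha$. This determines $N$
and $T$. So far, no lower bound on the $|b_k|$ has been used.

\smallskip
\emph{Step 5: removal of the control.} Assume
$b:=\min_{k\leq N}|b_k|>0$. The process $\tilde z$ is the solution starting at
$z'$ in which $\beta_k$ is replaced by $\beta_k+b_k^{-1}\int_0^\cdot f_k\,ds$,
for $k\leq N$. By Girsanov's theorem, the law of the shifted noise on $[0,T]$
has relative entropy at most $\frac12b^{-2}\,\E\int_0^T\sum_kf_k^2\,dt$ with
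respect to the original one. By Pinsker's inequality, \eqref{fk} and
\eqref{total}, the total variation distance between the law of $\tilde z(T)$ and
$P_T(z',\cdot)$ is at most $Cb^{-1}\la^6\Delta_0$.

On an extension of the probability space there is therefore a random variable
with law $P_T(z',\cdot)$ which differs from $\tilde z(T)$ with probability at
most $Cb^{-1}\la^6\Delta_0$. Together with $z(T)$, it forms a coupling for which
\[
\E\,\mathsf d_T^\alpha\leq\tfrac12\vartheta\Delta_0^\alpha+Cb^{-1}\la^6\Delta_0 .
\]
Since $\alpha<1$, condition (C3) holds for $\delta$ small enough.
\end{proof}

\begin{Lemma}\label{access}
Under Hypothesis \ref{H1}, condition {\rm(C4)} holds for every $R$, with
$z_*=(0,0)$.
\end{Lemma}

\begin{proof}
By \eqref{Vcontrols}, the set $\{V\leq R\}$ is bounded in $\X$. First take
$W=0$. By \eqref{langevin}, the function
$\HH_0=\frac12\|u\|^2+\frac12\|w\|^2+2\int\Phi(v)$ satisfies
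\[
\frac{d\HH_0}{dt}=-D-\int a\,\ell_y^2 .
\]
Hence $\|\ell\|_\infty\leq\|\ell_y\|\leq C_R$ for all times. This implies
$a\geq c_R>0$ and $\int\Phi(v)\leq C_R\|\ell_y\|^2$. So $\HH_0$ decays
exponentially, and $z(t)\to z_*$ in $\X$, uniformly on $\{V\leq R\}$.

Let $\delta'\leq1$. By Proposition \ref{wp}, there are $T'\geq1$ and
$\delta''>0$ such that $\|\ell_y(T')\|+\|u(T')\|\leq\delta'$ whenever
$V(z)\leq R$ and $\sup_{[0,T']}\|W\|_{H^2}\leq\delta''$. The last event has
positive probability, since $W$ is a centered Gaussian element of
$C([0,T'];H^2)$. We take for $R_*$ the supremum of $V$ on
$\{\|\ell_y\|+\|u\|\leq1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sets $\{z\in\X_0:\|\ell\|_{H^1}+\|u\|_{H^1_0}\leq R\}$ are compact in the
Polish space $\X_0$. By \eqref{expD} and Jensen's inequality,
$\E\int_0^tD\,ds\leq C(V(z)+t)$. Moreover, $\|u_y\|^2\leq\|v\|_\infty D$. In
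view of \eqref{Vcontrols} and \eqref{expV}, the measures
\[
\frac1t\int_0^tP_s(z_*,\cdot)\,ds,\qquad t\geq1,
\]
give these sets a mass which tends to one as $R\to\infty$, uniformly in $t$.
Since $P_t$ is Feller on $\X_0$, the Krylov--Bogoliubov theorem gives an
invariant measure, carried by the union of these sets. This proves part 1.

For part 2, take $\e$ from Lemma \ref{moments} and $\alpha_0$ from Lemma
\ref{contraction}. By \eqref{expV} and Lemma \ref{stability}, conditions (C1)
and (C2) hold for some $K=K(A,\gamma,B)$. The numbers $\alpha,R,\vartheta$ in
Theorem \ref{harris} thus depend only on $A,\gamma,B$, and so does the integer
$N$ provided by Lemma \ref{contraction}. If $b_1,\dots,b_N$ are nonzero, then
(C3) holds. Condition (C4) is Lemma \ref{access}, and Theorem \ref{harris}
concludes the proof.
\end{proof}

\section{Some consequences and remarks}

Assume that the hypotheses of part 2 of Theorem \ref{main} hold. The Eulerian
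variables are $(\rho,U)=(e^{-\ell},u)\circ q^{-1}$, and this map is continuous
from $\X_0$ to $C[0,1]\times L^2$. Hence, for every positive
$\rho(0)\in H^1$ of mass one and every $U(0)\in L^2$, the law of
$(\rho(t),U(t))$ converges weakly in $C[0,1]\times L^2$ to one and the same
limit. By \eqref{mumom} and \eqref{Vcontrols}, for some $c>0$,
\[
\int_\X\Big[(\max\rho)^c+(\min\rho)^{-c}
+\exp\Big(c\int_0^1\rho\,U^2dx\Big)\Big]d\mu<\infty .
\]
In particular, in the stationary regime the probability that the density is
smaller than $\delta$ somewhere is $O(\delta^c)$, however strong the noise.

Estimate \eqref{mixing} applies, up to a constant factor, to observables such as
$\int_0^1\rho\,\phi\,dx=\int\phi(q)$, with $\phi$ Lipschitz. By the Markov
property, \eqref{mixing} and (C1), the time correlations of any $\varphi$ as in
Theorem \ref{main} decay exponentially. Therefore
\[
\E\,\Big|\frac1t\int_0^t\varphi(z(s))\,ds-\int_\X\varphi\,d\mu\Big|^2
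=O(t^{-1}),\qquad z\in\X.
\]

\medskip

It is known from the deterministic theory that singularities of the density
persist \cite{hoff}. For this reason, Theorem \ref{main} has no counterpart in
total variation, even if all the modes are forced.

\begin{Theorem}
Assume Hypothesis \ref{H1}, and let $z=(\ell_0,0)\in\X$ with
$\ell_0\notin H^2$. Then $P_t(z,\cdot)$ and $P_t(z_*,\cdot)$ are mutually
singular for every $t\geq0$.
\end{Theorem}

\begin{proof}
Consider either of the two solutions. By \eqref{n}, $n$ is locally bounded in
$H^1$. For almost every $t$ we have $u(t)\in H^1$ almost surely. For such $t$,
\eqref{Fy} shows that $F(t,0)\in H^2$, and that $F(t,\cdot)$ belongs to
$L^2(0,t;H^2)$ and is bounded in $H^1$. By \eqref{kazh}, $\ell(t)\in H^2$ if and
only if $\ell(0)\in H^2$. So the two laws are singular for almost every $t$.
Their total variation distance is nonincreasing in $t$, and therefore they are
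singular for every $t$.
\end{proof}

We close with three limitations of the result.
\begin{enumerate}
\item The integer $N$ depends on the parameters and, in the original variables,
on the viscosity. We do not know whether a fixed number of modes suffices for
all viscosities, as in \cite{hm}.
\item The force has mean zero. A large mean force would add a linear drift to
$n$, and \eqref{friction} would then no longer prevent the formation of vacuum.
\item The proof is one-dimensional. Lemma \ref{pathwise} holds along particle
paths in any dimension, but the identity \eqref{Fy} and the monotonicity used in
\eqref{xieq} rely on the mass coordinate.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{bfhm} D. Breit, E. Feireisl, M. Hofmanov\'a, B. Maslowski,
\emph{Stationary solutions to the compressible Navier--Stokes system driven by
stochastic forces}, Probab. Theory Related Fields 174 (2019).

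\bibitem{bd} D. Bresch, B. Desjardins, \emph{Existence of global weak solutions
for a 2D viscous shallow water equations and convergence to the
quasi-geostrophic model}, Comm. Math. Phys. 238 (2003).

\bibitem{bkl} J. Bricmont, A. Kupiainen, R. Lefevere, \emph{Exponential mixing
of the 2D stochastic Navier--Stokes dynamics}, Comm. Math. Phys. 230 (2002).

\bibitem{bks} O. Butkovsky, A. Kulik, M. Scheutzow, \emph{Generalized couplings
and ergodic rates for SPDEs and other Markov models}, Ann. Appl. Probab. 30
(2020).

\bibitem{cf} S. Cerrai, M. Freidlin, \emph{Large deviations for the Langevin
equation with strong damping}, J. Stat. Phys. 161 (2015).

\bibitem{cgt} M. Coti Zelati, N. Glatt-Holtz, K. Trivisa, \emph{Invariant
measures for the stochastic one-dimensional compressible Navier--Stokes
equations}, Appl. Math. Optim. 83 (2021).

\bibitem{ems} W. E, J. C. Mattingly, Ya. Sinai, \emph{Gibbsian dynamics and
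ergodicity for the stochastically forced Navier--Stokes equation}, Comm. Math.
Phys. 224 (2001).

\bibitem{hairer} M. Hairer, \emph{Exponential mixing properties of stochastic
PDEs through asymptotic coupling}, Probab. Theory Related Fields 124 (2002).

\bibitem{hm} M. Hairer, J. C. Mattingly, \emph{Ergodicity of the 2D
Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164
(2006).

\bibitem{hms} M. Hairer, J. C. Mattingly, M. Scheutzow, \emph{Asymptotic
coupling and a general form of Harris' theorem with applications to stochastic
delay equations}, Probab. Theory Related Fields 149 (2011).

\bibitem{hoff} D. Hoff, \emph{Construction of solutions for compressible,
isentropic Navier--Stokes equations in one space dimension with nonsmooth
initial data}, Proc. Roy. Soc. Edinburgh Sect. A 103 (1986).

\bibitem{kanel} Ya. I. Kanel', \emph{On a model system of equations of
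one-dimensional gas motion}, Differ. Uravn. 4 (1968).

\bibitem{kash} A. V. Kazhikhov, V. V. Shelukhin, \emph{Unique global solution
with respect to time of initial-boundary value problems for one-dimensional
equations of a viscous gas}, J. Appl. Math. Mech. 41 (1977).

\bibitem{ks} S. Kuksin, A. Shirikyan, \emph{Mathematics of Two-Dimensional
Turbulence}, Cambridge University Press, 2012.

\bibitem{mar} D. Martirosyan, \emph{Exponential mixing for the white-forced
damped nonlinear wave equation}, Evol. Equ. Control Theory 3 (2014).

\bibitem{pego} R. L. Pego, \emph{Phase transitions in one-dimensional nonlinear
viscoelasticity: admissibility and stability}, Arch. Rational Mech. Anal. 97
(1987).

\bibitem{pin} I. Pinelis, \emph{Optimum bounds for the distributions of
martingales in Banach spaces}, Ann. Probab. 22 (1994).

\bibitem{tf} E. Tornatore, H. Fujita Yashima, \emph{One-dimensional stochastic
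equations for a viscous barotropic gas}, Ricerche Mat. 46 (1997).

\end{thebibliography}
\end{document}
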